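\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[Determining an unbounded Yang--Mills potential]{Determining a Schr\"odinger operator with an unbounded Yang--Mills potential from boundary measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy data of a matrix Schr\"odinger operator on a bounded open set in $\R^n$, $n\ge 3$, determine a unitary connection of class $L^p$, together with the electric potential, up to a gauge transformation, as soon as $p>3$. The exponent does not depend on the dimension, the rank is arbitrary, and no smallness is required. The proof combines a Carleman estimate valid on a subspace of small codimension with a rigidity theorem for $\db$--equations with rough coefficients on two-dimensional spheres.
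\end{abstract}

\maketitle

\section{Introduction and statement of result}

Let $\Omega$ be any bounded open subset of $\R^n$, $n\ge 3$, and let $N\ge 1$. This paper is concerned with the operator
\[
L_{A,q}u=-\sum_{j=1}^n(\p_j+iA^j)^2u+qu,\qquad u:\R^n\to\C^N.
\]
The magnetic, or Yang--Mills, potential $A=(A^1,\dots,A^n)$ and the electric potential $q$ are extended by zero outside $\Omega$, and for some $p>3$ they satisfy
\begin{equation}
\label{eq_class}
A^j=(A^j)^*\in L^p(\Omega,\C^{N\times N}),\qquad q\in (L^p\cap L^{n/2})(\Omega,\C^{N\times N}).
\end{equation}
We write $\nabla_A=\nabla+iA$. When $p<n$, the operator need not map $H^1$ to $H^{-1}$, and the appropriate energy space is
\[
H^1_A=\{u\in L^2(\R^n,\C^N):\nabla_Au\in L^2\}.
\]
Since the $A^j$ are Hermitian, the diamagnetic inequality $|\nabla|u||\le|\nabla_Au|$ holds. As in the scalar case \cite[Chapter 7]{LL}, mollification of the truncations $u\min(1,k/|u|)$ and a cutoff show that $C_0^\infty$ is dense in $H^1_A$. The distribution $L_{A,q}u$ is defined by the bounded form
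\[
Q_{A,q}(u,v)=(\nabla_Au,\nabla_Av)+(qu,v),\qquad u,v\in H^1_A,
\]
where $(\cdot,\cdot)$ is the $L^2$ scalar product, linear in the first argument.

To avoid taking traces, we define the set of the Cauchy data as
\[
C_{A,q}=\{(u|_{\R^n\setminus\Omega},L_{A,q}u):u\in H^1_A,\ L_{A,q}u=0\textrm{ in }\Omega\},
\]
the second entry being a distribution on $\R^n$. If $\p\Omega$ is Lipschitz and $A\in L^n$, then $H^1_A=H^1$, and $L_{A,q}u$ is the sum of a term computed from $u|_{\R^n\setminus\Omega}$ and the layer on $\p\Omega$ with density $\nu\cdot\nabla_Au$. Thus $C_{A,q}$ carries the same information as the usual set of pairs $(u|_{\p\Omega},\nu\cdot\nabla_Au|_{\p\Omega})$.

For general $\Omega$ and $A$, and $q\ge0$, the set $C_{A,q}$ is determined by the Dirichlet--to--Neumann form $f\mapsto Q_{A,q}(u_f,u_f)$ on smooth data. Here $f\in C_0^\infty(\R^n)$, and $u_f$ minimizes the energy in the closure of $f+C_0^\infty(\Omega)$. Indeed, polarization gives $L_{A,q}u_f$, the $u_f$ are dense among all solutions, and $Q_{A,q}(u_f,u_f)+\|f\|^2_{L^2(\R^n\setminus\Omega)}$ is comparable to $\|u_f\|^2_{H^1_A}$.

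The Cauchy data do not change under a gauge transformation
\[
(A,q)\mapsto (gAg^{-1}+i(\nabla g)g^{-1},\ gqg^{-1}),
\]
where $g$ takes values in the unitary group $U(N)$ and $g-I\in W^{1,p}_0(\Omega)$. The inverse problem asks whether this is the only ambiguity, and how rough the coefficients may be.

For $N=1$, the first result is due to Sun \cite{Sun}. After the works \cite{NSU,Tolmasky,Salo}, Krupchyk and Uhlmann proved uniqueness for continuous \cite{KU1}, and then for bounded \cite{KU2}, magnetic potentials. Haberman \cite{Haberman} treated small potentials in $W^{s,3}$, $s>0$, in dimension three. For $N>1$, uniqueness for smooth potentials is due to Eskin \cite{Eskin}; see also Ceki\'c \cite{Cekic}. In the smooth category much more is now known, since the metric and the connection can be recovered together from an arbitrary piece of the boundary, see \cite{OpenAI} for $N=2$ and \cite{CFKU} for $N=1$. Those results do not cover rough magnetic potentials.

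Scaling points to $A\in L^n$ as the limit of the theory. This is also the threshold for unique continuation with general first order terms \cite{Wolff,KT}. We show that for the inverse problem a fixed exponent suffices in all dimensions, for connections of any rank.

\begin{thm}
\label{thm_main}
Let $n\ge3$, $N\ge1$, and $p>3$. Let $\Omega\subset\R^n$ be bounded and open, and let $(A_1,q_1)$, $(A_2,q_2)$ satisfy \eqref{eq_class}. If $C_{A_1,q_1}=C_{A_2,q_2}$, then there is $g\in W^{1,p}_{\mathrm{loc}}(\R^n,U(N))$, equal to $I$ on the unbounded component of $\R^n\setminus\overline\Omega$, such that
\[
A_2=gA_1g^{-1}+i(\nabla g)g^{-1},\qquad q_2=gq_1g^{-1}.
\]
\end{thm}

For $n\ge4$ the theorem covers all Hermitian potentials in $L^n$ and goes below this space. In every dimension it covers $W^{1,2}\cap L^4$, the standard class of connections of finite Yang--Mills energy. We do not claim that the exponent is optimal. The range $p\le 3$, including the scale invariant case $p=n=3$, is not reached by our proof.

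There are two main difficulties. The first is that for $p<n$ one cannot expect a Carleman estimate to hold for all functions. We prove one, with the weight $e^{\tau e\cdot x}$, on a subspace of codimension $\varepsilon\tau^{n-2}$. There are about $\tau^{n-2}$ almost orthogonal approximate solutions with this weight, so most of their linear combinations can be corrected to exact ones. The idea of discarding few directions and then taking a trace is due to Chen, Jiang, Liu and Tao \cite{CJLT}. They introduced it for Calder\'on's problem with Sobolev conductivities, continuing the line of work in \cite{SU,HT,CR}. To handle large first order terms we use a convexified weight, as in \cite{KU1}, together with a Fourier multiplier of the type used by Caro and Rogers \cite{CR}.

The second difficulty is specific to $N>1$, where the Fourier transform does not finish the proof. One only obtains, on almost every two-dimensional plane, a complex gauge transformation between the two $\db$--operators. For smooth potentials, Eskin \cite{Eskin} shows that it depends holomorphically on the direction of the plane and applies Liouville's theorem. For rough potentials it is a priori neither differentiable nor locally integrable as a function of the plane. Our main new step is to replace planes by the larger family of all spheres, and to prove that the gauge transformations of two tangent spheres agree at the point of contact. Averaging over tangent spheres then gives the bound needed in Liouville's theorem. The differentiations are justified by a commutator estimate modelled on that of Constantin, E and Titi \cite{CET}.

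In Section \ref{sec_CGO} we construct families of complex geometric optics solutions. Theorem \ref{thm_main} is proved in Section \ref{sec_proof}, using the result on spheres, whose proof is postponed to Section \ref{sec_spheres}.

\section{Construction of families of complex geometric optics solutions}
\label{sec_CGO}

Throughout this section $(A,q)$ satisfies \eqref{eq_class}, $B_R=B(0,R)$, and $\|\cdot\|$ is the norm in $L^2(\R^n)$. For $\tau\ge1$ we equip $H^1_A$ with the norm
\[
\|u\|_\tau^2=\|\nabla_Au\|^2+\tau^2\|u\|^2,
\]
and denote the dual norm by $\|\cdot\|_{\tau,*}$. For a bounded real vector field $\Phi$, set
\[
Q^\Phi(u,v)=((\nabla_A+\Phi)u,(\nabla_A-\Phi)v)+(qu,v),\qquad P_\Phi u=Q^\Phi(u,\cdot).
\]
For a unit vector $e$ we thus have $P_{\tau e}=e^{-\tau e\cdot x}L_{A,q}e^{\tau e\cdot x}$.

Two standard facts will be used. Splitting $W\in L^n$ into a bounded part and a small part, we see from the diamagnetic and Sobolev inequalities that
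\begin{equation}
\label{eq_Ln}
\|Wu\|\le o(1)\|u\|_\tau,\qquad \tau\to\infty.
\end{equation}
Next, by the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Simon}, the Schatten $p$--norm of $F(x)h(D)$ is at most $C\|F\|_{L^p}\|h\|_{L^p}$ for $p\ge2$. Hence for each $\delta>0$,
\begin{equation}
\label{eq_KSS}
\|Fh(D)w\|\le \delta\|w\|
\end{equation}
for all $w$ in a closed subspace of $L^2$ of codimension at most $C\delta^{-p}\|F\|_{L^p}^p\|h\|_{L^p}^p$.

We begin with the high frequencies.

\begin{lem}
\label{lem_high}
There is $K=K(n)\ge4$, and for each $\tau\ge 1$ a closed subspace $Y\subset L^2$ of codimension $\mathcal O(\tau^{n-p})$, such that $4\tau\|v\|\le\|\nabla_Av\|$ for all $v\in Y\cap H^1_A$ with $\hat v=0$ in $\{|\xi|\le K\tau\}$.
\end{lem}

\begin{proof}
Put $\ell=(K\tau)^{-1}$, and fix a Schwartz function $\psi$ with $\int\psi=1$ and $\supp\hat\psi\subset B_1$. Then $\int\psi(h)v(x+\ell h)\,dh=0$. For almost all $(x,h)$, let $\mathcal U(x,h)\in U(N)$ be the parallel transport of $\nabla_A$ along the segment from $x+\ell h$ to $x$. We have
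\begin{gather*}
|v(x)-\mathcal Uv(x+\ell h)|\le \ell|h|\int_0^1|\nabla_Av|(x+s\ell h)\,ds,\\
|\mathcal U-I|\le\min(2,G),\qquad G(x,h)=\ell|h|\int_0^1|A|(x+s\ell h)\,ds.
\end{gather*}
Write
\[
v(x)=\int\psi(h)\big(v(x)-\mathcal Uv(x+\ell h)\big)dh+\int\psi(h)(\mathcal U-I)v(x+\ell h)\,dh.
\]
The first term has norm at most $C_n\ell\|\nabla_Av\|$. Let $c=(4\|\psi\|_{L^1})^{-1}$. In the second term, the region $G\le c$ contributes an operator of norm at most $1/4$. The region $G>c$ contributes an operator whose squared Hilbert--Schmidt norm is at most
\[
4N\ell^{-n}\iint|\psi(h)|^2(G/c)^p\,dx\,dh=\mathcal O(\ell^{p-n}).
\]
It therefore has norm at most $1/4$ on a closed subspace $Y$ of codimension $\mathcal O(\ell^{p-n})$. For $v\in Y$ we get $\|v\|\le 2C_n\ell\|\nabla_Av\|$, and we take $K=\max(4,8C_n)$.
\end{proof}

Fix a compactly supported function $0\le W\in L^p\cap L^n$, and introduce the Hilbert norm
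\[
\tn{u}^2=\tau^{-2}\|u\|_\tau^2+\|Wu\|^2.
\]
Our Carleman estimate is the following.

\begin{prop}
\label{prop_Carleman}
Let $R\ge1$, $|e|=1$, and $\varepsilon>0$. There is $C_\varepsilon$ such that for all large $\tau$ there is a closed subspace $Z\subset H^1_A$, of codimension at most $\varepsilon\tau^{n-2}$, with
\begin{equation}
\label{eq_Carleman}
\tn{v}\le C_\varepsilon\|P_{\tau e}v\|_{\tau,*},\qquad v\in Z,\quad \supp v\subset\overline{B_R}.
\end{equation}
\end{prop}

\begin{proof}
Take $e=e_1$. Let $0<\delta<1$ and $M\ge1$ be parameters. Constants implicit in $\lesssim$ are independent of $\delta$, $M$, $\tau$, and $o(1)$ refers to $\tau\to\infty$ with $\delta$, $M$ fixed. Set
\[
\varphi(x_1)=-2RM\sin(x_1/R),\qquad \Phi=(\tau+\varphi)e_1.
\]
With $E=\exp(2R^2M\cos(x_1/R))$ we have $Q^\Phi(v,w)=Q^{\tau e}(Ev,E^{-1}w)$. Multiplication by $E^{\pm1}$ is bounded in our norms uniformly in $\tau$, so it suffices to prove \eqref{eq_Carleman} for $P_\Phi$.

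Let $\Pi$ be the Fourier projection to $\{|\xi|\le K\tau\}$. Write $v_1=\Pi v\in H^\infty\subset H^1_A$ and $v_2=v-v_1$, and put
\begin{gather*}
s(\xi)=\frac{|\xi|^2-\tau^2}{\tau},\qquad m(\xi)=\sqrt M+|\xi_1|+\frac{|s(\xi)|}{\sqrt M},\\
X=\|m(D)v_1\|+\|v_2\|_\tau.
\end{gather*}
For $A=0$ and $q=0$ the operator $P_\Phi$ becomes
\[
P^0=\tau(s(D)-2\p_1)+\mathcal E,\qquad \mathcal E=-2\tau\varphi-2\varphi\p_1-\varphi'-\varphi^2.
\]
Both $\mathcal E$ and $\mathcal E^*$ have norm at most $C_M\tau$ on $\Pi L^2$. They shift frequencies by at most $2$, and $m\ge\tau/\sqrt M$ for $|\xi|\ge K\tau-2$. Therefore
\begin{equation}
\label{eq_offdiag}
\|(1-\Pi)P^0v_1\|\le C_MX,\qquad |(v_2,P^{0*}w)|\le C_MX\|w\|,\quad w\in\Pi L^2.
\end{equation}

Let us define the subspace. Put $F=|A|+|q|^{1/2}+W\in L^p$. By \eqref{eq_KSS}, there is a closed subspace $Y'\subset\Pi L^2$, of codimension $\mathcal O(\tau^{n-2p/3})$ in $\Pi L^2$, on which
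\begin{equation}
\label{eq_Yprime}
\|Fw\|+\tau^{-1}\|F\nabla w\|\le\tau^{2/3}\|w\|.
\end{equation}
We require that $v_2\in Y$ and $\Pi P^0v_1\in Y'$. As $p>3$, this amounts to $o(\tau^{n-2})$ linear conditions on $v$.

In the region $|\xi_1|+|s(\xi)|\le\tau/2$ we use $\xi_1$, $s$, and the direction of $(\xi_2,\dots,\xi_n)$ as coordinates, with Jacobian $\mathcal O(\tau^{n-2})$. Outside it, $m\ge\tau/(2\sqrt M)$. Hence
\begin{align*}
\int_{|\xi|\le K\tau}m^{-p}\,d\xi&\lesssim\tau^{n-2}\iint\frac{d\xi_1\,ds}{(\sqrt M+|\xi_1|+|s|/\sqrt M)^p}+C_M\tau^{n-p}\\
&\lesssim(M^{(3-p)/2}+o(1))\tau^{n-2}.
\end{align*}
Applying \eqref{eq_KSS} to $w=m(D)v_1$, we may therefore also require that
\begin{equation}
\label{eq_Fv}
\|Fv_1\|+\tau^{-1}\|F\nabla v_1\|\le\delta X.
\end{equation}
All these requirements hold on a closed subspace $Z$ with
\begin{equation}
\label{eq_codim}
\operatorname{codim}Z\lesssim(\delta^{-p}M^{(3-p)/2}+o(1))\tau^{n-2}.
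\end{equation}
From now on $v\in Z$, and we abbreviate $\Xi=\|P_\Phi v\|_{\tau,*}+(\delta+o(1))X$.

We first estimate $v_2$. For large $\tau$ we have $|\Phi|\le2\tau$, so Lemma \ref{lem_high} and \eqref{eq_Ln} give
\[
\Re Q^\Phi(v_2,v_2)=\|\nabla_Av_2\|^2-\|\Phi v_2\|^2+\Re(qv_2,v_2)\ge\tfrac12\|v_2\|_\tau^2.
\]
Moreover,
\begin{align*}
Q^\Phi(v_1,v_2)={}&(P^0v_1,v_2)+((\nabla+\Phi)v_1,iAv_2)\\
&+(iAv_1,(\nabla_A-\Phi)v_2)+(qv_1,v_2).
\end{align*}
By \eqref{eq_Ln}, \eqref{eq_offdiag} and \eqref{eq_Fv}, its modulus is $\lesssim(\delta+o(1))X\|v_2\|_\tau$. Testing $P_\Phi v$ against $v_2$, we obtain
\begin{equation}
\label{eq_v2}
\|v_2\|_\tau\lesssim\Xi.
\end{equation}

We next estimate $P^0v_1$. For $w\in Y'$ we have $\|w\|_\tau\lesssim\tau\|w\|$ and
\[
Q^\Phi(v,w)=(v,P^{0*}w)+((\nabla_A+\Phi)v,iAw)+(iAv,(\nabla-\Phi)w)+(qv,w).
\]
By \eqref{eq_Yprime} and \eqref{eq_Fv}, the contribution of $v_1$ to the last three terms is
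\[
\lesssim(\|F\nabla v_1\|+\tau\|Fv_1\|)\|w\|+\|Fv_1\|\|Fw\|\lesssim\delta\tau X\|w\|.
\]
The contribution of $v_2$ is
\[
\lesssim\|v_2\|_\tau(\|Fw\|+\tau^{-1}\|F\nabla w\|)\le\tau^{2/3}X\|w\|.
\]
Taking $w=\Pi P^0v_1$ and using \eqref{eq_offdiag}, we get $\|P^0v_1\|\lesssim\tau\Xi$. Consequently $\|Tv_1\|\lesssim\Xi$, where $T=s(D)-2\varphi-2\p_1$.

Now an integration by parts gives
\[
\|Tv_1\|^2=\|(s(D)-2\varphi)v_1\|^2+4\|\p_1v_1\|^2-4\int\varphi'|v_1|^2dx.
\]
Here $-\varphi'\ge M$ on $B_R$ and $|\varphi'|\le2M$ everywhere, while $v_1=-v_2$ outside $B_R$. Thus
\[
-\int\varphi'|v_1|^2dx\ge M\|v_1\|^2-3M\tau^{-2}X^2.
\]
Since $|\varphi|\le2RM$, it follows that $\|m(D)v_1\|\lesssim\Xi$. Together with \eqref{eq_v2} this yields $X\lesssim\Xi$.

We fix $\delta$ so small that the term $\delta X$ is absorbed, then $M$ so large that \eqref{eq_codim} gives the required codimension, and finally take $\tau$ large. Then $X\lesssim\|P_\Phi v\|_{\tau,*}$. Since $\tn{v}\lesssim X$ by \eqref{eq_Ln} and \eqref{eq_Fv}, the proposition follows.
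\end{proof}

We can now construct solutions. Let $\Sp_e$ be the unit sphere of $e^\perp$. For a linear map from a subspace of $\C^J$ to $(H^1_A,\tn{\cdot})$, we write $\tn{\cdot}_{\mathrm{HS}}$ for the Hilbert--Schmidt norm.

\begin{prop}
\label{prop_cgo}
Let $|e|=1$ and $\varepsilon>0$. There is $C_\varepsilon$ with the following property. Let $\eta>0$, let $\mathcal F\subset C_0^\infty(\R^n,\C^N)$ be finite, and let $\tau$ be large, depending on $\varepsilon$, $\eta$, $\mathcal F$. Suppose that $\theta_j\in\Sp_e$ and $b_j\in\mathcal F$, $1\le j\le J$, satisfy
\[
\|(e+i\theta_j)\cdot\nabla_Ab_j\|_{L^2(B_3)}\le\eta,
\]
and set $Uc=\sum_jc_je^{i\tau\theta_j\cdot x}b_j$ for $c\in\C^J$. Then there are a subspace $G\subset\C^J$ of codimension at most $\varepsilon\tau^{n-2}$ and a linear map $\mathcal R:G\to H^1_A$, with $\tn{\mathcal R}_{\mathrm{HS}}\le C_\varepsilon\eta\sqrt J$, such that for $c\in G$ the function
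\[
u=e^{\tau e\cdot x}(Uc+\mathcal Rc)\in H^1_A
\]
solves $L_{A,q}u=0$ in $B_2$.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of $v\in H^1_A$ supported in $\overline{B_3}$, with the norm $\|\cdot\|_\tau$. Let $f_c$ be the restriction of $P_{\tau e}Uc$ to $\mathcal H$. For $v\in\mathcal H$, put $\tilde v=e^{-i\tau\theta_j\cdot x}v$, so that $\|\tilde v\|_\tau\le2\|v\|_\tau$. As $\zeta=e+i\theta_j$ satisfies $\zeta\cdot\zeta=0$, we have
\[
Q^{\tau e}(e^{i\tau\theta_j\cdot x}b_j,v)=-2\tau(\zeta\cdot\nabla_Ab_j,\tilde v)+(\nabla_Ab_j,\nabla_A\tilde v)+(qb_j,\tilde v).
\]
The last two terms are $o(1)\|v\|_\tau$, uniformly in $j$. For the middle one this is seen by approximating $\nabla_Ab_j$ in $L^2$ by test functions and integrating by parts. Hence $c\mapsto f_c\in\mathcal H^*$ has Hilbert--Schmidt norm at most $3\eta\sqrt J$.

Apply Proposition \ref{prop_Carleman}, with $\varepsilon/2$ and $R=3$, to $P_{\tau e}$ and to its adjoint, which corresponds to $q^*$ and $-e$. Call the resulting subspaces $Z$ and $Z'$. For $v\in Z'\cap\mathcal H$ we have
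\[
|f_c(v)|\le C_\varepsilon\tau\|f_c\|_{\mathcal H^*}\|P_{\tau e}^*v\|_{\tau,*}.
\]
By the Riesz theorem there is $r_c\in H^1_A$, linear in $c$, such that $\|r_c\|_\tau\le C_\varepsilon\tau\|f_c\|_{\mathcal H^*}$ and $P_{\tau e}r_c+f_c$ vanishes on $Z'\cap\mathcal H$.

Take $\chi_1\in C_0^\infty(B_3)$ equal to one on $B_2$. Let $G$ consist of those $c$ for which $P_{\tau e}r_c+f_c$ vanishes on all of $\mathcal H$ and $\chi_1r_c\in Z$. These are at most $\varepsilon\tau^{n-2}$ linear conditions. For $c\in G$ set $\mathcal Rc=\chi_1r_c$. Then the equation holds in $B_2$, and \eqref{eq_Carleman} with the Leibniz rule gives
\[
\tn{\mathcal Rc}\le C_\varepsilon\|P_{\tau e}(\chi_1r_c)\|_{\tau,*}\le C_\varepsilon'(\|f_c\|_{\mathcal H^*}+\tau^{-1}\|r_c\|_\tau)\le C_\varepsilon''\|f_c\|_{\mathcal H^*}.
\]
This implies the Hilbert--Schmidt bound.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}
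\label{sec_proof}

We start with an integral identity in which the coefficients do not appear. Let $\B$ be a closed ball outside of which all the potentials vanish. Consider $u_k\in H^1_{A_k}$ such that
\begin{equation}
\label{eq_pair}
L_{A_1,q_1}u_1=0,\qquad L_{A_2,q_2^*}u_2=0
\end{equation}
in a neighborhood of $\B$. Let $\chi$ be a real test function supported in this neighborhood and equal to one near $\B$, and set
\[
\beta(u_1,u_2)=(\nabla\chi\cdot\nabla u_1,u_2)-(u_1,\nabla\chi\cdot\nabla u_2).
\]
By Green's formula this does not depend on $\chi$. If $A_1=A_2=A$, then subtracting $Q_{A,q_2}(\chi u_1,u_2)=0$ from $Q_{A,q_1}(u_1,\chi u_2)=0$ gives
\begin{equation}
\label{eq_Green}
\beta(u_1,u_2)+((q_1-q_2)u_1,u_2)=0.
\end{equation}
We say that the two operators \emph{match outside $\B$} if $\beta(u_1,u_2)=0$ for all pairs \eqref{eq_pair}.

\begin{prop}
\label{prop_match}
If $C_{A_1,q_1}=C_{A_2,q_2}$ and $\Omega\subset\B$, then the operators match outside $\B$.
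\end{prop}

\begin{proof}
There is $\tilde u\in H^1_{A_2}$ with $\tilde u=u_1$ outside $\Omega$ and $L_{A_2,q_2}\tilde u=L_{A_1,q_1}u_1$. Then $\beta(u_1,u_2)=\beta(\tilde u,u_2)$, which vanishes by \eqref{eq_Green} applied with both pairs of potentials equal to $(A_2,q_2)$.
\end{proof}

The matching property is conformally invariant. This is clear for translations and dilations. For $x_0\notin\B$, let $\kappa(x)=x_0+(x-x_0)/|x-x_0|^2$, regard $A$ as a one-form, and set
\begin{equation}
\label{eq_Kelvin}
A'=\kappa^*A,\qquad q'=|x-x_0|^{-4}q\circ\kappa,\qquad u'=|x-x_0|^{2-n}u\circ\kappa.
\end{equation}
This Kelvin transformation preserves the class \eqref{eq_class}. It satisfies $Q_{A',q'}(u',v')=Q_{A,q}(u,v)$ for $u,v$ compactly supported away from $x_0$. It therefore preserves both \eqref{eq_pair} and $\beta$, and the transformed operators match outside the ball $\kappa(\B)$.

Our second step is to insert the solutions of Section \ref{sec_CGO}. We write $\langle\cdot,\cdot\rangle$ for the Hermitian product in $\C^N$.

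\begin{prop}
\label{prop_amplitudes}
Assume that the operators match outside $\overline{B_1}$, and let $\chi\in C_0^\infty(B_2)$ be as above. For every unit vector $e$ and almost every $\theta\in\Sp_e$, the following holds with $\zeta=e+i\theta$. If $b_1,b_2\in L^\infty(B_5,\C^N)$ satisfy
\begin{equation}
\label{eq_transport}
\zeta\cdot\nabla_{A_1}b_1=0,\qquad\bar\zeta\cdot\nabla_{A_2}b_2=0,
\end{equation}
then
\begin{equation}
\label{eq_orth1}
\int(\zeta\cdot\nabla\chi)\langle b_1,b_2\rangle\,dx=0.
\end{equation}
If $A_1=A_2$, then also
\begin{equation}
\label{eq_orth2}
\int\langle(q_1-q_2)b_1,b_2\rangle\,dx=0.
\end{equation}
\end{prop}

\begin{proof}
Let $I_\theta(b_1,b_2)$ be the integral in \eqref{eq_orth1} or in \eqref{eq_orth2}. Correspondingly, let $\mathcal B(v_1,v_2)$ be
\[
(2\tau)^{-1}\beta(e^{\tau e\cdot x}v_1,e^{-\tau e\cdot x}v_2)\qquad\textrm{or}\qquad((q_1-q_2)v_1,v_2).
\]
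Take $W=|q_1-q_2|^{1/2}$. Then $|\mathcal B(v_1,v_2)|\le C\tn{v_1}\,\tn{v_2}$, the norm of $v_k$ being formed with $A_k$. By the hypothesis and \eqref{eq_Green}, $\mathcal B(v_1,v_2)=0$ whenever $e^{\tau e\cdot x}v_1$ and $e^{-\tau e\cdot x}v_2$ solve \eqref{eq_pair} in $B_2$.

For $\gamma\in\mathbb N$ and $\eta>0$, let $\Theta(\gamma,\eta)$ be the open set of $\theta\in\Sp_e$ for which there are $b_1,b_2\in C_0^\infty(B_4)$ with
\begin{equation}
\label{eq_approx}
\begin{gathered}
|b_1|,|b_2|\le\gamma,\qquad \Re I_\theta(b_1,b_2)>1,\\
\|\zeta\cdot\nabla_{A_1}b_1\|_{L^2(B_3)}+\|\bar\zeta\cdot\nabla_{A_2}b_2\|_{L^2(B_3)}<\eta.
\end{gathered}
\end{equation}
Suppose the conclusion fails for some $\theta$. Normalizing, mollifying and cutting off the amplitudes, we see that $\theta\in\Theta(\gamma):=\bigcap_\eta\Theta(\gamma,\eta)$ for some $\gamma$. So it suffices to show that $\Theta(\gamma)$ is a null set.

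Assume that its measure exceeds $\mu>0$. Below, $C$ may depend on $\gamma$ and $\mu$, but not on $\varepsilon$, $\eta$, $\tau$, or on the parameter $a$ to be introduced. Given $\eta$, choose finitely many disjoint compact sets $\Theta_\alpha\subset\Sp_e$, of total measure at least $\mu$, on each of which \eqref{eq_approx} holds with a fixed pair of amplitudes. Let $\theta_1,\dots,\theta_J$ be a maximal $\tau^{-1}$--separated subset of their union, so that $C^{-1}\tau^{n-2}\le J\le C\tau^{n-2}$. Let $b_{1,j},b_{2,j}$ be the amplitudes attached to $\theta_j$.

Proposition \ref{prop_cgo}, applied to $(A_1,q_1,e)$ and $(A_2,q_2^*,-e)$, gives maps $U_k$, $\mathcal R_k$ and subspaces $G_k$. Put $G=G_1\cap G_2$, so that $\dim G^\perp\le C\varepsilon J$. The trace
\[
\mathcal T=\sum_c\mathcal B(U_1c,U_2c),
\]
taken over an orthonormal basis of $\C^J$, does not depend on the basis. In the standard basis its terms are $I_{\theta_j}(b_{1,j},b_{2,j})+o(1)$. Hence $|\mathcal T|\ge J/2$ for large $\tau$.

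For an upper bound, note that the points $\tau\theta_j$ are $1$--separated, so that
\[
\Big\|\sum c_je^{i\tau\theta_j\cdot x}\Big\|_{L^2(B_4)}\le C|c|.
\]
Terms of $U_kc$ belonging to different sets $\Theta_\alpha$ are orthogonal up to $\mathcal O(\tau^{-\infty})$. Thus $\|U_kc\|\le C|c|$ for large $\tau$. The same bound holds for $\tau^{-1}\nabla_{A_k}U_kc$, apart from the terms where $\nabla_{A_k}$ falls on the amplitudes, and these have squared Hilbert--Schmidt norm $o(J)$. Splitting $W$ at a height $a\ge1$, we conclude that
\[
\tn{U_k}_{\mathrm{HS}}^2\le CJ,\qquad \tn{U_k|_{G^\perp}}_{\mathrm{HS}}^2\le C\big(a^2\varepsilon+\|W1_{W>a}\|^2+o(1)\big)J.
\]
For $c\in G$ we have $\mathcal B(U_1c+\mathcal R_1c,U_2c+\mathcal R_2c)=0$. Computing $\mathcal T$ in a basis adapted to $G\oplus G^\perp$, and using the Cauchy--Schwarz inequality, we get
\[
|\mathcal T|\le C\big(a^2\varepsilon+\|W1_{W>a}\|^2+C_\varepsilon\eta+C_\varepsilon^2\eta^2+o(1)\big)J.
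\]
Choosing $a$, $\varepsilon$, $\eta$ and $\tau$, in this order, we reach a contradiction.
\end{proof}

The third step is to interpret these relations on individual planes. We need invertible solutions of a matrix $\db$--equation. Let $\db^{-1}$ denote convolution with $1/(\pi z)$.

\begin{lem}
\label{lem_frame}
Let $D\subset\C$ be a disc, $2<r<\infty$, and $\|a\|_{L^r(D,\C^{d\times d})}\le\gamma$. There is an invertible solution of $\db E+aE=0$ in $D$ such that $\|E^{\pm1}\|_{W^{1,r}(D)}\le C(D,r,d,\gamma)$.
\end{lem}

\begin{proof}
Extend $a$ by zero. On small discs, invertible solutions are given by a Neumann series, and they differ by holomorphic right factors. Every holomorphic vector bundle on $\C$ is trivial \cite[Theorem 30.4]{Forster}, so there is a global invertible solution.

For the uniform bound it suffices to consider a sequence $a_k\to a$ weakly in $L^r(D)$. Let $E$ correspond to $a$, and put $\mathcal K_kf=\db^{-1}(E^{-1}(a_k-a)Ef)$. These operators are uniformly bounded from $C(\overline D)$ to $W^{1,r}(D)$, which is compactly embedded in $C(\overline D)$. Also, $\mathcal K_kf\to0$ uniformly for each $f$. Hence $\|\mathcal K_k^2\|\to0$ on $C(\overline D)$, and $(1+\mathcal K_k)^{-1}I$ tends to $I$ uniformly while staying bounded in $W^{1,r}$. For large $k$ the matrices $E\,(1+\mathcal K_k)^{-1}I$ are the required solutions for $a_k$.
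\end{proof}

Let $\cA$ be a one-form with coefficients in $L^p(\R^n,\C^{d\times d})$, vanishing outside $\B$, and let $t_0\in\C^d$. An oriented two-dimensional round sphere or plane $S\not\subset\B$ is a Riemann surface. We call it \emph{transparent} for $(\cA,t_0)$ if $\cA|_S\in L^p(S)$ and there is $t\in W^{1,p}_{\mathrm{loc}}(S,\C^d)$ with
\begin{equation}
\label{eq_transparent}
\db t+(\cA|_S)^{0,1}t=0\quad\textrm{on }S,\qquad t=t_0\quad\textrm{on }S\setminus\B.
\end{equation}
This notion is invariant under inversions centered outside $\B$. By Lemma \ref{lem_frame}, it is a closed condition on $\cA|_S\in L^p$, and hence a measurable condition on $S$.

For a unit vector $e$, let $g_e$ be the solution of the ordinary differential equation
\begin{equation}
\label{eq_ode}
e\cdot(\nabla+\cA)g_e=0,\qquad g_e=t_0\quad\textrm{for }x\cdot e\ll0,
\end{equation}
defined on almost every line parallel to $e$. The following result is proved in Section \ref{sec_spheres}. It does not require $\cA$ to be skew-Hermitian.

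\begin{prop}
\label{prop_spheres}
Let $p>3$ and $\B=\overline{B_1}$. Assume that almost every oriented two-sphere of radius in $(2,3)$ is transparent for $(\cA,t_0)$. Then there is a measurable function $g$, equal to $t_0$ outside $\B$, such that for almost every $e$ we have $g_e=g$ almost everywhere.
\end{prop}

Let us now recover the connection. Assume that the operators match outside $\B=\overline{B_1}$, and let $\zeta$ be as in Proposition \ref{prop_amplitudes}. Write $x=(z,x'')$ with $z=x\cdot\zeta$, so that $\zeta\cdot\nabla=2\db$, and let $D=\{|z|<5\}$.

We claim that for almost every $x''$, the relation \eqref{eq_orth1} holds with integration over $D\times\{x''\}$ only, for all solutions of \eqref{eq_transport} in $W^{1,p}(D)$. Otherwise, for some $\gamma$ and all $x''$ in a set of positive measure, there are solutions of norm at most $\gamma$ for which the integral equals one. Such pairs form a compact subset of $C(\overline D)^2$ depending measurably on $x''$. A measurable selection, extended by zero to the other values of $x''$, contradicts \eqref{eq_orth1}. The same argument applies to \eqref{eq_orth2} when $A_1=A_2$.

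Fix such a plane meeting $\B$, and let $E_k$ be given by Lemma \ref{lem_frame} for $a=\frac i2\zeta\cdot A_k$. For $v,v'\in\C^N$ and $l=0,1,\dots$, the functions
\begin{equation}
\label{eq_test}
b_1=z^lE_1v,\qquad b_2=(E_2^{-1})^*v'
\end{equation}
solve \eqref{eq_transport}. Hence $\int_D(\db\chi)z^lE_2^{-1}E_1=0$ for all $l\ge0$. The matrix $E_2^{-1}E_1$ is holomorphic in the annulus $D\setminus\B$, and its negative Laurent coefficients therefore vanish. So it extends from the annulus to a holomorphic matrix $H$ in $D$. Then $t=E_2HE_1^{-1}$ equals $I$ outside $\B$ and solves \eqref{eq_transparent} with
\begin{equation}
\label{eq_hom}
\cA t=i(A_2t-tA_1),\qquad t_0=I.
\end{equation}
Thus almost every oriented plane is transparent.

Under the assumptions of the theorem, we may suppose that $\Omega\subset\B$, and Proposition \ref{prop_match} applies. For each $x_0\notin\B$ the preceding argument is valid for the transformed operators \eqref{eq_Kelvin}, after a translation and a dilation. It shows that almost every oriented sphere through $x_0$ is transparent for \eqref{eq_hom}. By Fubini's theorem on the manifold of pairs $(x_0,S)$ with $x_0\in S\setminus\B$, almost every oriented sphere not contained in $\B$ is transparent.

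Let $g$ be given by Proposition \ref{prop_spheres}. As $A_1$ and $A_2$ are Hermitian, each $g_e$ is unitary, and so is $g$. Using \eqref{eq_ode} for $n$ linearly independent directions, we find
\[
\nabla g+i(A_2g-gA_1)=0.
\]
Hence $g\in W^{1,p}_{\mathrm{loc}}$ and $A_2=gA_1g^{-1}+i(\nabla g)g^{-1}$. Since $g$ is locally constant outside $\overline\Omega$, it equals $I$ on the unbounded component.

It remains to show that $V=gq_1g^{-1}-q_2$ vanishes. Multiplication by $g$ maps $H^1_{A_1}$ onto $H^1_{A_2}$, intertwines $L_{A_1,q_1}$ with $L_{A_2,gq_1g^{-1}}$, and is the identity outside $\B$. So $L_{A_2,gq_1g^{-1}}$ and $L_{A_2,q_2}$ match outside $\B$. Apply an inversion \eqref{eq_Kelvin}, and put
\[
\lambda=|x-x_0|^{-4},\qquad V'=\lambda\, V\circ\kappa,\qquad a=\tfrac i2\zeta\cdot A_2'.
\]
On almost every plane, \eqref{eq_orth2} and \eqref{eq_test}, with $E_1=E_2=E$, give $\int z^lE^{-1}V'E=0$ for all $l\ge0$. Therefore
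\[
s=E\,\db^{-1}(E^{-1}V'E)\,E^{-1}
\]
vanishes outside $\kappa(\B)$ and satisfies $\db s+[a,s]=V'$.

The image of the plane under $\kappa$ is a sphere with the metric $\lambda|dz|^2$. For a fixed $w\in\R^n\setminus\{0\}$, the Hessian of $w\cdot x$ on a round sphere is a multiple of the metric. This means that $\lambda^{-1}\db(w\cdot\kappa)$ is holomorphic. Multiplying $s$ by this function, we get $\tilde s$ with
\[
\db\tilde s+[a,\tilde s]=(V\circ\kappa)\,\db(w\cdot\kappa).
\]
In other words, the sphere is transparent for the one-form acting on $\C^{N\times N}\oplus\C$ by
\[
\cA(s,c)=(i[A_2,s]-cV\,w\cdot dx,\ 0),\qquad t_0=(0,1).
\]
As before, Proposition \ref{prop_spheres} applies, and it yields a function $(s_0,1)$ with $s_0=0$ outside $\B$. By \eqref{eq_ode}, $|s_0|$ is bounded by a constant times the integral of $|V|$ along lines of a fixed direction, so $s_0\in L^p$. Using $n$ independent directions we find that $s_0\in W^{1,1}$ and
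\[
\nabla s_0+i[A_2,s_0]=Vw.
\]
Thus $|s_0|$ is constant on almost every line in a fixed direction orthogonal to $w$. Hence $s_0=0$, and so $V=0$. This proves Theorem \ref{thm_main}.

\section{Rigidity of the $\db$--equation on spheres}
\label{sec_spheres}

In this section we prove Proposition \ref{prop_spheres}. It suffices to show that, when $n=3$, there is a function $g$ with $g_e=g$ almost everywhere for \emph{every} $e$.

Indeed, each two-sphere in $\R^n$ spans a unique affine three-space. By Fubini's theorem the hypotheses hold in almost every such space. Consequently, for almost every three-dimensional linear subspace, $g_e=g_{e'}$ almost everywhere in $\R^n$ for all $e,e'$ in that subspace. This then holds for almost every pair $(e,e')$, which gives $g$. For $x\notin\B$ we have $g_e(x)=t_0$ for an open set of directions, so $g=t_0$ outside $\B$.

Let therefore $n=3$. We may assume that $p\le4$, and we fix $r\in(2,2p/3)$. A sphere is described by its center and radius, $\sigma=(y,\rho)\in\Sigma=\R^3\times(2,3)$, and its points are $y+\rho\omega$, $\omega\in\Sp^2$. We write $t_\sigma(\omega)$ for the solution of \eqref{eq_transparent}. Estimates for $t_\sigma$ depend on
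\[
\cM(\sigma)=\int_{\Sp^2}|\cA(y+\rho\omega)|^r\,d\omega.
\]
The next lemma, where $p>3$ is used, allows us to cut off the spheres on which $\cM$ is large.

\begin{lem}
\label{lem_majorant}
There is $\cN\in W^{1,1}_{\mathrm{loc}}(\Sigma)$ such that $\cM\le\cN$ almost everywhere.
\end{lem}

\begin{proof}
We have $f=|\cA|^r\in L^s$, with $s=p/r\in(3/2,2)$. Let $f=\sum_{j\ge0}f_j$ be a Littlewood--Paley decomposition, and put $\cM_j(\sigma)=\int f_j(y+\rho\omega)\,d\omega$. Spherical integration has the multiplier $4\pi\sin(\rho|\xi|)/(\rho|\xi|)$. So, for fixed $\rho$, the maps $f\mapsto\cM_j$ and $f\mapsto2^{-j}\nabla_\sigma\cM_j$ have norm $\mathcal O(1)$ on $L^1$ and $\mathcal O(2^{-j})$ on $L^2$. By interpolation,
\[
\int_\Sigma\big(|\cM_j|^s+|2^{-j}\nabla\cM_j|^s\big)\,d\sigma\le C2^{-2j(s-1)}.
\]
Thus $|\cM_j|^s$ has norm $\mathcal O(2^{j-2j(s-1)})$ in $W^{1,1}$. Since $2(s-1)>1$, the series
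\[
\cN=\sum_{j\ge0}\big(2^{-j\varepsilon}+2^{j\varepsilon(s-1)}|\cM_j|^s\big)
\]
converges in $W^{1,1}_{\mathrm{loc}}$ for small $\varepsilon>0$. Its $j$th term is at least $|\cM_j|$.
\end{proof}

We now work near a fixed sphere $(y_0,\rho_0)$. After a rotation, $|y_0+\rho_0(0,0,1)|\ge2$. We use the stereographic coordinate, and the orientation it defines,
\[
\omega(z)=\frac{(2\Re z,\,2\operatorname{Im}z,\,|z|^2-1)}{1+|z|^2}.
\]
A computation gives
\[
\db\omega=\mu\zeta,\qquad\mu=(1+|z|^2)^{-2},\qquad\zeta=(1-z^2,\,i(1+z^2),\,2z).
\]
For $\sigma$ near $(y_0,\rho_0)$, the equation \eqref{eq_transparent} reads
\begin{equation}
\label{eq_t}
\db t+at=0,\qquad a=\rho\mu b,\qquad b(\sigma,z)=\zeta(z)\cdot\cA(y+\rho\omega(z)).
\end{equation}
Moreover, $b=0$ and $t=t_0$ for $|z|\ge\Lambda$, where $\Lambda$ is an absolute constant. Put $D=\{|z|<2\Lambda\}$.

Let $\mathcal X=\p_\rho-\omega\cdot\nabla_y$. This vector field changes the radius of a sphere while keeping one of its points, and the tangent plane there, fixed. Since $\zeta$ is holomorphic and $\mathcal Xb=0$, we have
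\begin{equation}
\label{eq_structure}
\zeta\cdot\nabla_ya=\db b,\qquad\mathcal Xa=\mu b.
\end{equation}

Let $\|a\|_{L^r(D)}\le\gamma$, and let $w\in L^r$ be supported in $|z|\le\Lambda$. With $L=\db+a$ we have
\begin{equation}
\label{eq_2D}
\begin{gathered}
\|w\|_{W^{1,r}}\le C_\gamma\|Lw\|_{L^r},\qquad\|w\|_{H^{1/2}}\le C_\gamma\|Lw\|_{H^{-1/2}},\\
\|w\|_{L^1}\le C_\gamma\|Lw\|_{W^{1,r}(D)^*}.
\end{gathered}
\end{equation}
For $a=0$ these are standard properties of $\db^{-1}$. The general case follows from Lemma \ref{lem_frame}, because $\db(E^{-1}w)=E^{-1}Lw$ and functions in $W^{1,r}$ are multipliers of all the spaces involved. In particular, $t_\sigma$ is unique and measurable in $\sigma$. If $\cM(\sigma),\cM(\sigma')\le\gamma$, then
\begin{equation}
\label{eq_tbounds}
\|t_\sigma\|_{L^\infty}+\|t_\sigma\|_{W^{1,r}(D)}\le C_\gamma,\qquad\|t_\sigma-t_{\sigma'}\|_{H^{1/2}}\le C_\gamma\|a_\sigma-a_{\sigma'}\|_{H^{-1/2}},
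\end{equation}
with constants independent of $(y_0,\rho_0)$.

In the next two proofs, integrals in $\sigma$ are over a small neighborhood of $(y_0,\rho_0)$.

\begin{lem}
\label{lem_half}
We have $\int\|a_{\sigma+h}-a_\sigma\|_{H^{-1/2}}^2\,d\sigma=o(|h|)$ as $h\to0$.
\end{lem}

\begin{proof}
It suffices to prove this for $\omega\mapsto\cA(y+\rho\omega)$, in the norm of $H^{-1/2}(\Sp^2)$. The kernel $|\omega-\omega'|^{-1}$ acts on spherical harmonics of degree $l$ as multiplication by $4\pi/(2l+1)$. So $\|e^{i\omega\cdot\xi}\|^2_{H^{-1/2}}$ is comparable to
\[
\iint\frac{e^{i(\omega-\omega')\cdot\xi}}{|\omega-\omega'|}\,d\omega\,d\omega'=\frac{8\pi^2}{|\xi|}\int_0^2\frac{\sin(|\xi|s)}s\,ds\le C\langle\xi\rangle^{-1},
\]
where the equality follows by averaging over the direction of $\xi$. Differentiation of $e^{i(y+\rho\omega)\cdot\xi}$ in $\sigma$ costs a factor $C|\xi|$ in this norm. By Plancherel's theorem in $y$, the integral in question is at most
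\[
C\int|\hat\cA(\xi)|^2\min(1,|h|^2\langle\xi\rangle^2)\langle\xi\rangle^{-1}\,d\xi.
\]
As $\cA\in L^2$, this is $o(|h|)$ by dominated convergence.
\end{proof}

We come to the main point. If $\cA$ were smooth, \eqref{eq_structure} would show that $\zeta\cdot\nabla_yt+bt$ is a compactly supported solution of \eqref{eq_t}, hence zero, and then the same would follow for $\mathcal Xt$. These identities survive in the following form.

\begin{lem}
\label{lem_identities}
Let $\eta\in C_0^\infty(\R)$ and $\psi=\eta(\cN)$. In the sense of distributions in $(\sigma,z)$,
\begin{align}
\zeta\cdot\nabla_y(\psi t)+\psi bt&=(\zeta\cdot\nabla_y\psi)t,\label{eq_id1}\\
\mathcal X(\psi t)&=(\mathcal X\psi)t.\label{eq_id2}
\end{align}
\end{lem}

\begin{proof}
Take $\eta_1\in C_0^\infty(\R)$ equal to one near $\supp\eta$, and set
\[
\psi_1=\eta_1(\cN),\qquad u=\psi t,\qquad a'=\psi_1a,\qquad b'=\psi_1b.
\]
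Wherever one of $\psi,\psi_1,\nabla\psi,\nabla\psi_1$ is nonzero, $\cM$ is bounded. There $a$ and $b$ are bounded in $L^r(D)$, and \eqref{eq_tbounds} holds with a fixed constant. Both $u$ and $t\p_j\psi$ are annihilated by $\db+a'$, where $\p_j$ is any of the four derivatives in $\sigma$. From \eqref{eq_structure} we get
\begin{equation}
\label{eq_structure2}
\zeta\cdot\nabla_ya'=\db b'+(\zeta\cdot\nabla_y\psi_1)a,\qquad\mathcal Xa'=\mu b'+(\mathcal X\psi_1)a.
\end{equation}
To justify the product rule here, first truncate and then mollify $\cA$, noting that $a\nabla\psi_1\in L^1$.

A bounded function $f\in W^{1,1}$ satisfies $\int|f(\sigma+h)-f(\sigma)|^2d\sigma=o(|h|)$. Indeed, its difference quotients are uniformly integrable, while its increments are bounded and tend to zero in measure. Applying this to $\psi$ and $\psi_1$, and using Lemma \ref{lem_half} and \eqref{eq_tbounds}, we get
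\begin{equation}
\label{eq_increments}
\int\Big(\|a'_{\sigma+h}-a'_\sigma\|^2_{H^{-1/2}}+\|u_{\sigma+h}-u_\sigma\|^2_{H^{1/2}(D)}\Big)d\sigma=o(|h|).
\end{equation}

From now on a subscript $\delta$ denotes convolution in $\sigma$ with a standard mollifier $k_\delta$. The symbol $o(1)$ denotes a term tending to zero in $L^1_\sigma(W^{1,r}(D)^*)$ as $\delta\to0$. Any term tending to zero in $L^1_{\sigma,z}$ is of this kind. Since $\int\p_jk_\delta=0$, we have
\begin{align*}
\p_j\big((a'u)_\delta&-a'_\delta u_\delta\big)(\sigma)\\
&=\int\p_jk_\delta(h)\big(a'(\sigma-h)-a'_\delta(\sigma)\big)\big(u(\sigma-h)-u_\delta(\sigma)\big)\,dh.
\end{align*}
Multiplication is bounded from $H^{-1/2}\times H^{1/2}(D)$ to $W^{1,r}(D)^*$ when the first factor is supported in $|z|\le\Lambda$. As $\|\p_jk_\delta\|_{L^1}=\mathcal O(\delta^{-1})$, it follows from \eqref{eq_increments} that this commutator is $o(1)$.

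Put
\[
L_\delta=\db+a'_\delta,\qquad Y_j=\p_ju_\delta-(t\p_j\psi)_\delta,
\]
and write the four functions $Y_j$ as $(Y_y,Y_\rho)$. They vanish for $|z|\ge\Lambda$, where $t=t_0$. The estimates \eqref{eq_2D} hold for $L_\delta$ uniformly in $\sigma$ and $\delta$. Both $(a't\p_j\psi)_\delta$ and $a'_\delta(t\p_j\psi)_\delta$ converge in $L^1$ to $a't\p_j\psi$. Differentiating the equation $\db u_\delta+(a'u)_\delta=0$, we therefore obtain
\begin{equation}
\label{eq_Y}
L_\delta Y_j=-(\p_ja'_\delta)u_\delta+o(1).
\end{equation}
The last terms in \eqref{eq_structure2} make no contribution in the limit, because
\[
(a\p_j\psi_1)_\delta u_\delta\to(\p_j\psi_1)au=0\quad\textrm{in }L^1.
\]

As $\zeta$ is holomorphic, \eqref{eq_Y} and \eqref{eq_structure2} give
\[
L_\delta(\zeta\cdot Y_y)=-(\db b'_\delta)u_\delta+o(1).
\]
On the other hand,
\[
L_\delta(b'_\delta u_\delta)=(\db b'_\delta)u_\delta-b'_\delta(a'u)_\delta+a'_\delta b'_\delta u_\delta.
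\]
Since $a',b'\in L^2$ and $u$ is bounded, the sum of the last two terms converges in $L^1$ to $[a',b']u$. This is zero, $a'$ being a scalar multiple of $b'$. By the last estimate in \eqref{eq_2D},
\[
\zeta\cdot Y_y+b'_\delta u_\delta\to0\quad\textrm{in }L^1,
\]
which is \eqref{eq_id1}. Finally, using $\db\omega=\mu\zeta$, \eqref{eq_Y} and \eqref{eq_structure2}, we get
\[
L_\delta(Y_\rho-\omega\cdot Y_y)=-\mu(b'_\delta u_\delta+\zeta\cdot Y_y)+o(1)=o(1).
\]
So $Y_\rho-\omega\cdot Y_y\to0$ in $L^1$, which is \eqref{eq_id2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_spheres}]
The identities of Lemma \ref{lem_identities} are trivial near $z=\infty$, and they are invariant under rotations if $\zeta$ is understood as a tangent vector of type $(0,1)$ at $\omega$. So they hold on all of $\Sigma\times\Sp^2$. We use them with $\psi_k=\eta(\cN/k)$, where $\eta=1$ on $[0,1]$, and we pass to the variables $(x,\rho,\omega)$ with $x=y+\rho\omega$. Let
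\[
T(x,\rho,\omega)=t_{(x-\rho\omega,\rho)}(\omega).
\]

First, $T$ does not depend on $\rho$. In the new variables $\mathcal X=\p_\rho$. For almost every $(x,\omega)$, the function $\rho\mapsto\cN(x-\rho\omega,\rho)$ is locally absolutely continuous. Hence $\psi_k=1$ on any given compact interval for large $k$, and \eqref{eq_id2} gives $T=T(x,\omega)$.

Second, $T(x,\cdot)$ is bounded for almost every $x$. For fixed $\omega$, the map $(\rho,\omega')\mapsto v=\rho(\omega'-\omega)$ is injective for $\omega'\neq\omega$, with Jacobian $\rho^2(1-\omega\cdot\omega')=|v|^2/2$. Thus
\[
\int_2^3\cM(x-\rho\omega,\rho)\,d\rho\le2\int\frac{|\cA(x+v)|^r}{|v|^2}\,dv=:\gamma(x).
\]
The right hand side is finite for almost every $x$ and does not depend on $\omega$. So $\cM(x-\rho\omega,\rho)\le\gamma(x)$ for a set of $\rho$ of positive measure. By the first step and \eqref{eq_tbounds}, $|T(x,\omega)|\le C_{\gamma(x)}$ for almost every $\omega$.

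Third, $T$ does not depend on $\omega$. The derivative in $\bar z$ at fixed $x$ is $\db-\rho\mu\zeta\cdot\nabla_y$ in the old variables. By \eqref{eq_t} and \eqref{eq_id1}, for almost every $(x,\rho)$ we have, in distributions on $\Sp^2$,
\[
\db(\psi_kT)=-\rho\mu(\zeta\cdot\nabla_y\psi_k)T.
\]
Here $|\nabla\psi_k|\le Ck^{-1}|\nabla\cN|$, and $\omega\mapsto|\nabla\cN|(x-\rho\omega,\rho)$ is integrable for almost every $(x,\rho)$. Since $T(x,\cdot)$ is bounded, we may let $k\to\infty$ and conclude that it is holomorphic on $\Sp^2$. By Liouville's theorem, $T=g(x)$.

It remains to identify $g$. For almost every $(\rho,\omega)$, the function $\cN(\cdot-\rho\omega,\rho)$ belongs to $W^{1,1}_{\mathrm{loc}}(\R^3)$, the products $\psi_kg$ are bounded, and \eqref{eq_id1} reads
\[
\zeta\cdot\big(\nabla(\psi_kg)+\psi_k\cA g-g\nabla\psi_k\big)=0\quad\textrm{in }\R^3.
\]
Choose three such pairs $(\rho,\omega)$ whose vectors $\zeta$ span $\C^3$, and let $\Psi_k$ be the product of the three corresponding cutoffs. Multiplying each equation by the other two cutoffs, which are bounded and in $W^{1,1}_{\mathrm{loc}}$, we find that $\Psi_kg\in W^{1,1}_{\mathrm{loc}}$ and
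\[
\nabla(\Psi_kg)+\Psi_k\cA g=g\nabla\Psi_k.
\]
Let $e$ be any unit vector. On almost every line parallel to $e$ the three functions $\cN(\cdot-\rho\omega,\rho)$ are locally bounded, so $\Psi_k=1$ on any given compact interval for large $k$. Hence $e\cdot(\nabla+\cA)g=0$ on almost every such line. Since $g=t_0$ outside $\B$, we get $g=g_e$ almost everywhere, as required.
\end{proof}

\end{document}
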